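# Optimal empirical Bayes regret in high dimensions via information density

Claude

*Autonomous unpublished manuscript*

**Abstract.** The regret of empirical Bayes estimation is well understood in one dimension, but the known multivariate bounds become vacuous before the dimension $d$ reaches the order of $\log n$. We give a non-asymptotic formula for the minimax regret of any decision problem with bounded loss and estimable risk. The regret is essentially the largest drop in Bayes risk obtained by revealing the parameter whenever its information density exceeds $\log n$. For $d$ independent coordinates, an arbitrary joint prior and $n=e^{Rd}$, this yields an exact single-letter limit, which falls to zero at the Shannon capacity of the model. For the Poisson model we determine the critical window. We also show that the nonparametric maximum likelihood estimator can fail above capacity, while a one-pass recursion succeeds. In fixed dimension we prove the lower bounds conjectured by Jana, Polyanskiy and Wu, with exact logarithmic factors.

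**Keywords:** Empirical Bayes; compound decisions; mixture models; Poisson model; channel capacity.

## 1 Introduction

Suppose we observe count vectors $Y^{(1)},\dots,Y^{(n)}\in\mathbb Z_+^d$. The coordinates of $Y^{(i)}$ are independent Poisson variables with mean vector $\theta^{(i)}\in[0,h]^d$, and the mean vectors are drawn independently from a prior $G$. Let $f_G$ be the resulting mixture. If $G$ were known, squared error would be minimized by the posterior mean $\delta_G$, whose coordinates are
$$\delta_{G,j}(y)=(y_j+1)\frac{f_G(y+e_j)}{f_G(y)}.\tag{1}$$
The empirical Bayes (EB) approach of Robbins [Rob51, Rob56] learns this rule from the data, through an estimate of either $f_G$ ($f$-modeling) or $G$ ($g$-modeling). The excess risk over $\delta_G$ is called the regret.

For $d=1$ the minimax regret has order $\frac1n(\frac{\log n}{\log\log n})^2$ [BGR13, PW21]. Jana, Polyanskiy and Wu [JPW22] attained this rate by $g$-modeling with minimum-distance estimators, which include the nonparametric maximum likelihood estimator (NPMLE). In dimension $d$ they obtained the upper bound $\frac1n(\frac{\log n}{\log\log n})^{d+1}$, and conjectured that such a dependence on $d$ is unavoidable. We confirm this for every fixed $d$ in Section 6.

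Bounds of this form say nothing once $d$ is a large multiple of $\log n/\log\log n$, and they leave more basic questions open. How many observations does EB need in dimension $d$? With fewer observations, how much can be gained over the minimax estimator, which learns nothing? Which feature of the model determines the answers?

We answer these questions for general models and losses. The relevant quantity is the information density $i_P(\theta;y)=\log\frac{f_\theta(y)}{f_P(y)}$ of a prior $P$. In words, Theorem 1 states:

> With $n$ observations, the minimax regret is the largest amount by which the Bayes risk of a prior $P$ drops if the statistician is told $\theta$ whenever $i_P(\theta;Y)>\log n$.

This holds up to a small additive error and a factor in $n$ that is polynomial in the metric entropy. The same formula governs Robbins's compound problem. It also governs the supervised problem, in which the training parameters are observed.

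For $d$ conditionally independent coordinates the formula can be evaluated. Let $b(\nu)$ and $I(\nu)$ be the Bayes risk and the mutual information of a prior $\nu$ in the *scalar* model. When $n=e^{Rd}$, the minimax regret per coordinate converges to
$$\rho(R)=\sup\{b(\nu):I(\nu)\ge R\},\qquad \sup\emptyset=0,\tag{2}$$
for every $R>0$ other than the capacity $\mathsf C=\sup_\nu I(\nu)$ (Theorem 2). In the Poisson model this has three consequences.

- Until $R$ reaches the mutual information of the least favorable prior, no procedure has asymptotically smaller worst-case regret than the minimax estimator.
- Up to capacity, the regret follows the concave curve (2) and stays bounded away from zero.
- At capacity, the regret drops to zero along a Gaussian tail, in a window of width $\sqrt d$ in $\log n$ (Theorem 3).

The choice of estimator now matters at the exponential scale. The NPMLE, applied in sample, can have nonvanishing regret strictly above capacity. In contrast, Newton's recursion with a suitable step size has small regret at every prior whose information density is typically below $\log n$ (Section 5).

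### 1.1 Related works

Robbins [Rob64] proved asymptotic optimality of EB rules for general losses and a fixed prior. Finite-sample theory has concentrated on squared loss in fixed dimension. For the Gaussian model see [JZ09, SG20] and the recent sharp results [CW26, HM26]. For the Poisson model see [BGR13, PW21, JPW22, JPTW23], and [KPT26] for functions of the mean. The multivariate Poisson results in [JPW22, JPTW23, FF26] are upper bounds. We know of no earlier determination of the minimax EB regret when $d$ is of order $\log n$.

The comparison of information density with $\log n$ is classical in other problems. It underlies threshold decoding [Sha57], soft covering [Wyn75, HV93], channel dispersion [Str62, PPV10] and importance sampling [CD18]. It also appears in studies of memorization by denoisers built from a noiseless training set [BBBM24, HKG26]. Those studies concern specific denoisers, whereas we optimize over all procedures, allow noisy training data, and find the value of the regret on both sides of the threshold.

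Our proofs borrow several ideas. The lower bound uses Shannon's random code. The upper bound combines soft covering with multiplicative weights [FS97], used as in [TTV09] to fit a distribution against adaptively chosen tests. It then uses sample compression [LW86] and the loss estimates of universal denoising [WOSVW05]. Lemma 7 uses Poisson thinning, as in [BGR13], for a task studied for discrete channels in [Ord13]. The recursion of Section 5 is Newton's [New02, MT09], and our analysis starts from the telescoping identity in [OLL17]. The fixed-dimensional lower bound follows the perturbation scheme of [PW21], with a min–max argument in place of their special-function computations.

### 1.2 Organization

Section 2 states the main results. Section 3 proves the general formula, and Section 4 evaluates it for product models. Section 5 compares two concrete estimators. Section 6 treats fixed dimension. The remaining proofs are in the appendices.

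### 1.3 Notations

Logarithms are natural, and $\mathcal P(S)$ is the set of probability measures on $S$. We write $P(g)=\int g\,dP$, $\mathrm{TV}(f,g)=\frac12\int|f-g|$ and $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$. Under $\mathbb E_P$ and $\mathbb P_P$, we have $\theta\sim P$ and $Y\mid\theta\sim f_\theta$. The standard normal upper tail is $Q$. Superscripts in parentheses index observations, and subscripts on vectors index coordinates.

## 2 Problem formulation and results

### 2.1 Decision problems and regret

A decision problem consists of a parameter set $S$, jointly measurable densities $f_\theta(y)$, an action set $\mathcal A$, and a measurable loss $L:S\times\mathcal A\to[0,1]$. All spaces are standard Borel. We normalize the loss so that $L(\theta,a^*(\theta))=0$ for some measurable $a^*$. A rule $\delta$ has risk $r_\delta(\theta)=\mathbb E_\theta L(\theta,\delta(Y))$. We put $r_\delta(G)=G(r_\delta)$ and denote the Bayes risk by $B(G)=\inf_\delta r_\delta(G)$.

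We consider three notions of minimax regret, allowing randomized procedures in each.

- **Empirical Bayes.** The regret is $\inf_{\hat\delta}\sup_{G\in\mathcal P(S)}\{\mathbb E\,r_{\hat\delta}(G)-B(G)\}$, where $\hat\delta$ is trained on $n$ independent draws from $f_G$.
- **Supervised.** The definition is the same, but $\hat\delta$ also sees the $n$ parameters behind those draws.
- **Compound.** With $G_n$ the empirical distribution of deterministic $\theta^{(1)},\dots,\theta^{(n)}\in S$, the regret is
$$\inf_{\hat a}\sup_{\theta^{(1)},\dots,\theta^{(n)}}\Big\{\frac1n\sum_{i=1}^n\mathbb E\,L\big(\theta^{(i)},\hat a^{(i)}(Y^{(1)},\dots,Y^{(n)})\big)-B(G_n)\Big\}.$$

In Sections 2–4, $\mathsf{Regret}_n(S)$ stands for any one of the three. Define
$$B_\gamma(P)=\inf_\delta\mathbb E_P\big[L(\theta,\delta(Y))\mathbf 1\{i_P(\theta;Y)\le\gamma\}\big],\qquad
\Phi_S(\gamma)=\sup_{P\in\mathcal P(S)}\{B(P)-B_\gamma(P)\}.\tag{3}$$
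Thus $B_\gamma(P)$ is the Bayes risk when $\theta$ is revealed on the event $\{i_P>\gamma\}$.

The upper bound needs two conditions at a given accuracy $\varepsilon\in(0,1)$.

**Assumption 1** (Finite approximation). There are sets $S_0\subset S$ and $\mathcal A_0\subset\mathcal A$ with at most $N$ elements each, $N\ge3$, and measurable maps $\theta\mapsto\bar\theta\in S_0$ and $a\mapsto\bar a\in\mathcal A_0$, such that for all $\theta,a$,
$$\mathrm{TV}(f_\theta,f_{\bar\theta})\le\varepsilon,\qquad|L(\theta,a)-L(\bar\theta,a)|\le\varepsilon,\qquad|L(\theta,a)-L(\theta,\bar a)|\le\varepsilon.$$

**Assumption 2** (Estimable risk). There is $\kappa\ge1$ such that every rule $\delta$ admits a statistic $\psi_\delta$ with $|\psi_\delta|\le\kappa$ and $\sup_\theta|\mathbb E_\theta\psi_\delta(Y)-r_\delta(\theta)|\le\varepsilon$.

### 2.2 Main results

**Theorem 1** (General formula). *Let $\varepsilon\in(0,1)$ and $\gamma\ge0$.*

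*(a) If $n\le\varepsilon^2e^\gamma$, then $\mathsf{Regret}_n(S)\ge\Phi_S(\gamma)-2\varepsilon$.*

*(b) Under Assumptions 1 and 2, if $n\ge32\kappa^2\varepsilon^{-6}(\log N)^3e^\gamma$, then $\mathsf{Regret}_n(S)\le\Phi_S(\gamma)+17\varepsilon$.*

**Remark 1.**

(i) Observing the training parameters is therefore worth at most a factor polynomial in $\kappa$, $1/\varepsilon$ and $\log N$ in the sample size.

(ii) Assumption 2 cannot be dropped. For a Bernoulli observation with mean in $[0,1]$ and squared loss, $\Phi_S(\gamma)\le2e^{-\gamma}$. Yet the point mass at $1/2$ and the uniform prior on $\{0,1\}$ generate the same data, so the EB regret does not vanish.

(iii) The estimator in (b) is of $g$-modeling type: it is the Bayes rule over $\mathcal A_0$ of a prior selected from a finite sieve. We make no claim that it is efficiently computable. Since the errors in Theorem 1 are additive, the theorem is not meant to give rates when the regret is very small.

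We now turn to product models, built from scalar densities $\{p_t:t\in\Theta\}$ and a scalar loss $\ell:\Theta\times A\to[0,1]$. For $\theta\in\Theta^d$ and $a\in A^d$, set
$$f_\theta(y)=\prod_{j=1}^dp_{\theta_j}(y_j),\qquad L(\theta,a)=\frac1d\sum_{j=1}^d\ell(\theta_j,a_j).$$
The prior on $\Theta^d$ is *not* assumed to be a product.

**Assumption 3.** The set $\Theta$ is a compact subset of a Euclidean space, and $A$ is a compact metric space. The loss $\ell$ is continuous, with $\min_a\ell(t,a)=0$. The map $t\mapsto p_t$ is pointwise continuous and Lipschitz in total variation, and $\sup_tp_t$ is integrable. Distinct priors $\nu\in\mathcal P(\Theta)$ have distinct mixtures $p_\nu$.

This covers the Poisson and Gaussian models with bounded means, and every finite channel with linearly independent rows. After rescaling, it covers squared and absolute error. As in the introduction, $b(\nu)$ is the scalar Bayes risk and $I(\nu)=\int\mathrm{KL}(p_t\|p_\nu)\,\nu(dt)$.

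**Theorem 2** (High dimensions). *Let Assumption 3 hold.*

*(a) There is a sequence $\eta_d\to0$, depending only on the scalar model, such that for every nonempty Borel $S\subset\Theta^d$ and every $n\ge d^4$,*
$$\Phi_S(\log n+\log d)-\eta_d\le\mathsf{Regret}_n(S)\le\Phi_S(\log n-4\log d)+\eta_d.$$

*(b) If $d\to\infty$ and $\frac{\log n}d\to R\in(0,\infty)$ with $R\ne\mathsf C$, then $\mathsf{Regret}_n(\Theta^d)\to\rho(R)$, where $\rho$ is defined in (2).*

Next we resolve the case $R=\mathsf C$ for the Poisson model, with $\Theta=A=[0,h]$ and $\ell(t,a)=(t-a)^2$. Section 4.3 shows that a unique prior $\nu^*$ attains $\mathsf C$. Let $V$ be the variance of $\log\frac{p_t(X)}{p_{\nu^*}(X)}$ for $t\sim\nu^*$ and $X\mid t\sim p_t$. Both $V$ and $b(\nu^*)$ are positive.

**Theorem 3** (Critical window). *In the Poisson model, if $\log n=\mathsf Cd+z\sqrt d+o(\sqrt d)$ for a fixed $z\in\mathbb R$, then*
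$$\mathsf{Regret}_n([0,h]^d)\to b(\nu^*)\,Q\big(z/\sqrt V\big).$$

**Remark 2.** Since $b$ and $I$ are concave, $\rho$ is concave and nonincreasing on $[0,\mathsf C)$. In the Poisson model, let $\nu_0$ be a least favorable prior, so that $b(\nu_0)=\sup_\nu b(\nu)$ is the scalar minimax risk. Then $\rho(R)=b(\nu_0)$ for $R\le I(\nu_0)$, and the coordinatewise minimax rule attains this value without any training data. For all $R<\mathsf C$ we have $\rho(R)\ge b(\nu^*)>0$.

## 3 Proof of the general formula

For the lower bound, the prior is uniform on a random codebook somewhat larger than the sample. The learner rarely meets a codeword twice, while the oracle decodes whenever the information density is large.

For the upper bound, we build a family of about $\exp(e^\gamma)$ rules that contains a good rule for every prior. The data are used only to select one of them. We write $\Phi=\Phi_S$.

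### 3.1 Proof of Theorem 1(a)

Fix $P\in\mathcal P(S)$ and a rule $\delta$. Draw $c_1,\dots,c_M$ independently from $P$, and let $G_c$ be their empirical distribution. Define the rule $\delta_c$ as follows. If some $k$ satisfies $f_{c_k}(y)>e^\gamma f_P(y)$, it outputs $a^*(c_k)$ for the first such $k$. Otherwise it outputs $\delta(y)$.

Suppose $Y$ is generated from a given codeword. Any other codeword $c_k$ is independent of $Y\sim f_P$, so it passes the test with probability
$$\iint f_P\,\mathbf 1\{f_\theta>e^\gamma f_P\}\,dP(\theta)\le e^{-\gamma}.$$
If no other codeword passes, the loss is $L(\theta,\delta(Y))\mathbf 1\{i_P\le\gamma\}$. Hence
$$\mathbb E\,r_{\delta_c}(G_c)\le\mathbb E_P\big[L(\theta,\delta(Y))\mathbf 1\{i_P\le\gamma\}\big]+(M-1)e^{-\gamma}.\tag{4}$$

For the supervised and EB problems, take $M=\lceil n/\varepsilon\rceil$ and the prior $G_c$. With probability at least $1-\varepsilon$, the index of the test codeword is not among the $n$ training indices. Given such indices, the test pair has the law induced by $P$ and is independent of all training pairs. Every learner therefore has average risk at least $(1-\varepsilon)B(P)\ge B(P)-\varepsilon$.

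For the compound problem, take $M=n$ and $\theta^{(i)}=c_i$. The pairs $(\theta^{(i)},Y^{(i)})$ are independent, so the average risk is at least $B(P)$.

In both cases $(M-1)e^{-\gamma}\le\varepsilon$. Subtracting (4) and optimizing over $\delta$ and $P$ proves the claim. ∎

### 3.2 A small family of rules

**Lemma 4.** *Under Assumption 1, for each $\gamma\ge0$ there is a finite set $\mathcal D$ of rules with $\log(2|\mathcal D|)\le16\varepsilon^{-4}(\log N)^3e^\gamma$ such that, for every $G\in\mathcal P(S)$,*
$$\min_{\delta\in\mathcal D}r_\delta(G)\le B(G)+\Phi(\gamma)+12\varepsilon.$$

*Proof.* Put $T=\lceil\varepsilon^{-2}\log N\rceil$ and $m=\lceil\varepsilon^{-2}e^\gamma\log(2N)\rceil$. To each array $c=(c_{kl})\in S_0^{T\times m}$ we attach the following recursion. Let $P_1$ be uniform on $S_0$. For $k=1,\dots,T$, breaking ties in a fixed order, define
$$\begin{aligned}
\delta_k(y)&=\arg\min_{a\in\mathcal A_0}\sum_{\theta\in S_0}P_k(\theta)f_\theta(y)L(\theta,a),\\
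w_k(\theta,y)&=f_\theta(y)\mathbf 1\{f_\theta(y)\le e^\gamma f_{P_k}(y)\},\\
\delta_k'(y)&=\arg\min_{a\in\mathcal A_0}\frac1m\sum_{l=1}^mw_k(c_{kl},y)L(c_{kl},a),\\
u_k(\theta)&=\int w_k(\theta,y)L(\theta,\delta_k'(y)),\qquad v_k=r_{\delta_k}-u_k\in[-1,1],\\
P_{k+1}(\theta)&\propto P_k(\theta)e^{\varepsilon v_k(\theta)}.
\end{aligned}$$
Let $\mathcal D$ consist of all the rules $\delta_k$ obtained from all arrays. Then $|\mathcal D|\le TN^{Tm}$, so $\log(2|\mathcal D|)\le2Tm\log N$. The size bound follows from $T\le2\varepsilon^{-2}\log N$ and $m\le4\varepsilon^{-2}e^\gamma\log N$.

*Step 1: a bound for every array.* We have $P_k(r_{\delta_k})\le B(P_k)+\varepsilon$ by Assumption 1, and $P_k(u_k)\ge B_\gamma(P_k)$ by (3). Thus $P_k(v_k)\le\Phi(\gamma)+\varepsilon$.

For each $\theta\in S_0$, the inequality $P_{T+1}(\theta)\le1$ and Hoeffding's lemma give
$$\varepsilon\sum_kv_k(\theta)\le\log N+\sum_k\log P_k(e^{\varepsilon v_k})\le\log N+\varepsilon\sum_kP_k(v_k)+\frac{T\varepsilon^2}2.$$
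Consequently,
$$\frac1T\sum_{k=1}^Tr_{\delta_k}(\theta)\le\frac1T\sum_{k=1}^Tu_k(\theta)+\Phi(\gamma)+\frac52\varepsilon\qquad\text{for all }\theta\in S_0.\tag{5}$$

*Step 2: a random array.* Let $\bar G$ be the law of $\bar\theta$ under $G$, and draw the entries of $c$ independently from $\bar G$. Condition on the first $k-1$ rows, which determine $P_k$ and $w_k$. Put
$$J(y,a)=\sum_\theta\bar G(\theta)w_k(\theta,y)L(\theta,a),$$
and let $\hat J(y,a)$ be the empirical version that $\delta'_k$ minimizes. Since $w_k(\theta,y)\le f_\theta(y)$,
$$\bar G(u_k)=\int J(y,\delta_k'(y))\le\int\min_{a\in\mathcal A_0}J+2\int\max_{a\in\mathcal A_0}|\hat J-J|\le B(\bar G)+\varepsilon+2\int\max_{a\in\mathcal A_0}|\hat J-J|.$$

The summands of $\hat J(y,a)$ are independent and lie in $[0,e^\gamma f_{P_k}(y)]$. Their second moment is at most $e^\gamma f_{P_k}(y)f_{\bar G}(y)$. The maximal form of Bernstein's inequality [BLM13, Theorem 2.10 and Corollary 2.6] gives
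$$\mathbb E\max_{a\in\mathcal A_0}|\hat J-J|\le\sqrt{\frac{2e^\gamma f_{P_k}(y)f_{\bar G}(y)\log(2N)}m}+\frac{e^\gamma f_{P_k}(y)\log(2N)}{3m}.$$
Since $\int\sqrt{f_{P_k}f_{\bar G}}\le1$, the right side integrates to at most $\sqrt2\,\varepsilon+\varepsilon^2/3\le2\varepsilon$. Hence $\mathbb E\,\bar G(u_k)\le B(\bar G)+5\varepsilon$.

*Step 3: conclusion.* Average (5) over $\theta\sim\bar G$ and over the array. It follows that some $\delta\in\mathcal D$ satisfies $r_\delta(\bar G)\le B(\bar G)+\Phi(\gamma)+8\varepsilon$. By Assumption 1, $|r_\delta(G)-r_\delta(\bar G)|\le2\varepsilon$ for every rule. Passing from $\bar G$ to $G$ therefore costs at most $4\varepsilon$. ∎

### 3.3 Proof of Theorem 1(b)

Let $\hat\delta$ minimize $\hat r_\delta=\frac1n\sum_i\psi_\delta(Y^{(i)})$ over $\mathcal D$. The condition on $n$ implies $n\ge2\kappa^2\varepsilon^{-2}\log(2|\mathcal D|)$. Assumption 2 and Hoeffding's maximal inequality give
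$$\mathbb E\max_{\delta\in\mathcal D}|\hat r_\delta-r_\delta(G)|\le\varepsilon+\kappa\sqrt{2\log(2|\mathcal D|)/n}\le2\varepsilon.$$
By Lemma 4, $\mathbb E\,r_{\hat\delta}(G)\le B(G)+\Phi(\gamma)+16\varepsilon$. This settles the EB problem, and hence the supervised one.

In the compound problem the observations are still independent, so the same bounds hold with $G=G_n$. Take $\hat a^{(i)}=\hat\delta(Y^{(i)})$. A second use of Hoeffding's maximal inequality gives
$$\mathbb E\max_{\delta\in\mathcal D}\Big\{\frac1n\sum_iL(\theta^{(i)},\delta(Y^{(i)}))-r_\delta(G_n)\Big\}\le\varepsilon,$$
which completes the proof. ∎

## 4 Proofs for product models

We use three lemmas, proved in Appendix A. For $\theta\in\Theta^d$, let $\nu_\theta$ be the empirical distribution of its coordinates. The first two lemmas hold under Assumption 3.

**Lemma 5.** *The risk function of every scalar rule is continuous. For each $\eta>0$ there are scalar rules $a_1,\dots,a_J$, with risk functions $g_1,\dots,g_J$, and bounded statistics $\varphi_1,\dots,\varphi_J$, such that:*

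- *every scalar risk function is uniformly within $\eta$ of some $g_k$;*
- *$\sup_t|\mathbb E_t\varphi_k-g_k(t)|\le\eta$ for every $k$.*

**Lemma 6.** *Let $\mathcal K\subset\mathcal P(\Theta)$ be weakly compact, with $I(\nu)<R$ for all $\nu\in\mathcal K$. Then, for some $s>0$,*
$$\sup_{P\in\mathcal P(\Theta^d)}\mathbb P_P\big[\nu_\theta\in\mathcal K,\ i_P(\theta;Y)>d(R-s)\big]\to0\qquad(d\to\infty).$$

**Lemma 7.** *In the Poisson model with squared loss, for any two rules $\delta^1,\delta^2$ with values in $[0,h]^d$, there is a randomized rule $\tilde\delta$ such that, for all $\theta\in[0,h]^d$,*
$$r_{\tilde\delta}(\theta)\le\mathbb E_\theta\min_{k=1,2}L(\theta,\delta^k(Y))+(4h^{3/2}+h^{5/2})d^{-1/6}.$$

### 4.1 Proof of Theorem 2(a)

The lower bound is Theorem 1(a) with $\varepsilon=d^{-1/2}$. For the upper bound, fix $\varepsilon$ and verify the two assumptions.

Partition $\Theta$ into Borel cells of diameter at most $c_\varepsilon/d$, and choose a point of $S$ in each product cell that meets $S$. Let $\mathcal A_0$ be the $d$-th power of a fine finite net of $A$. Total variation is subadditive over coordinates and $\ell$ is uniformly continuous. So for small $c_\varepsilon$, Assumption 1 holds with $\log N=O_\varepsilon(d\log d)$.

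Next apply Lemma 5 with $\eta=\varepsilon/2$. Given a rule $\delta$, a coordinate $j$ and the other observations $y_{-j}$, the map $y_j\mapsto\delta_j(y)$ is a scalar rule. Let $k(j,y_{-j})$ be the first index $k$ for which $g_k$ is within $\eta$ of its risk function. This index is measurable, because the uniform distance can be computed on a countable dense set. Put
$$\psi_\delta(y)=\frac1d\sum_{j=1}^d\varphi_{k(j,y_{-j})}(y_j).$$
Under $\theta$, the variable $Y_j$ is independent of $Y_{-j}$. Conditioning on $Y_{-j}$ in the $j$-th term gives $|\mathbb E_\theta\psi_\delta-r_\delta(\theta)|\le\varepsilon$. Thus Assumption 2 holds, with $\kappa$ independent of $d$.

For large $d$ we have $32\kappa^2\varepsilon^{-6}(\log N)^3\le d^4$. Theorem 1(b) then applies with $\gamma=\log n-4\log d$. Since $\varepsilon$ was arbitrary, the claim follows. ∎

### 4.2 Proof of Theorem 2(b)

By part (a), it suffices to show that $\Phi_{\Theta^d}(\gamma)\to\rho(R)$ whenever $\gamma/d\to R$. Write $\rho=\rho(R)$.

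*Lower bound.* We may assume $R<\mathsf C$. If $I(\nu)>R$, take $P=\nu^{\otimes d}$. Then $B(P)=b(\nu)$, and the law of large numbers gives $B_\gamma(P)\le\mathbb P_P[i_P\le\gamma]\to0$. If $I(\nu)=R$, first mix $\nu$ with a small amount of a prior whose mutual information exceeds $R$, and use the concavity of $I$ and $b$. Hence $\liminf\Phi_{\Theta^d}(\gamma)\ge\rho$.

*Upper bound.* Fix $\eta>0$ and take $a_k,g_k,\varphi_k$ from Lemma 5. The function $b$ is an infimum of continuous linear functionals, so the set $\mathcal K=\{\nu:b(\nu)\ge\rho+\eta\}$ is compact. By (2), $I<R$ on $\mathcal K$.

Put $\hat g_k=\frac1d\sum_j\varphi_k(Y_j)$, and let $a_k(Y)$ denote $a_k$ applied to each coordinate. By Chebyshev's inequality, with probability $1-o(1)$ uniformly in $\theta$,
$$|\hat g_k-\nu_\theta(g_k)|\le2\eta\quad\text{and}\quad L(\theta,a_k(Y))\le\nu_\theta(g_k)+\eta\qquad\text{for all }k.\tag{6}$$

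Given any prior $P$ and any rule $\delta$, define a new rule by two cases.

- If $\min_k\hat g_k\le\rho+4\eta$, output $a_k(Y)$ for a minimizing $k$. On the event (6), the loss is at most $\rho+7\eta$.
- Otherwise output $\delta(Y)$. On the event (6), we have $b(\nu_\theta)\ge\min_k\nu_\theta(g_k)-\eta\ge\rho+\eta$, so $\nu_\theta\in\mathcal K$.

By Lemma 6, the event $\{\nu_\theta\in\mathcal K,\ i_P>\gamma\}$ has probability $o(1)$. Therefore, uniformly in $P$ and $\delta$,
$$B(P)\le\mathbb E_P\big[L(\theta,\delta(Y))\mathbf 1\{i_P\le\gamma\}\big]+\rho+7\eta+o(1).$$
This gives $\limsup\Phi_{\Theta^d}(\gamma)\le\rho+7\eta$. ∎

### 4.3 Proof of Theorem 3

We first collect the properties of $\nu^*$. The proof of Lemma 6 shows that each set $\{\nu:I(\nu)<R\}$ is open, so $I$ attains its maximum $\mathsf C>0$. By the saddle-point theorem for capacity [Kem74; PW25, Chapter 5], all maximizers have the same mixture $q$, and
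$$\mathrm{KL}(p_t\|q)\le\mathsf C\quad\text{for all }t,$$
with equality almost everywhere under any maximizer. Identifiability makes the maximizer $\nu^*$ unique.

The prior $\nu^*$ is not a point mass, so its posterior given $X=0$ is not either, and $b(\nu^*)>0$. If $V$ were zero, $p_t/q$ would be constant for $\nu^*$-almost every $t>0$, contradicting $\mathrm{KL}(p_t\|q)=\mathsf C>0$.

Since $\nu^*$ charges $(0,h]$, we have $q(x)\ge c^{1+x}/x!$ for some $c>0$. Hence, for $m\le3$,
$$p_t(x)\Big|\log\frac{p_t(x)}{q(x)}\Big|^m\le O(1)\Big(q(x)+(1+x)^3\frac{h^x}{x!}\Big)$$
uniformly in $t$ and $x$. So $\log(p_t/q)$ has uniformly bounded third absolute moments under $p_t$, and its variance $v(t)$ is continuous. Moreover, $\nu^*(v)=V$.

Let $\delta^*$ apply the scalar Bayes rule of $\nu^*$ to each coordinate, and let $g^*$ be the risk function of that scalar rule. By Theorem 2(a), it suffices to find the limit of $\Phi_{[0,h]^d}(\gamma)$ for $\gamma=\mathsf Cd+z\sqrt d+o(\sqrt d)$.

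*Lower bound.* For $P=(\nu^*)^{\otimes d}$, the law of large numbers and the central limit theorem give
$$B(P)-B_\gamma(P)\ge\mathbb E_P\big[L(\theta,\delta^*(Y))\mathbf 1\{i_P>\gamma\}\big]\to b(\nu^*)Q(z/\sqrt V).$$

*Upper bound.* Apply Lemma 7 to $\delta^*$ and an arbitrary rule $\delta$. Bound the minimum by the loss of $\delta$ on $\{i_P\le\gamma\}$, and by the loss of $\delta^*$ elsewhere. Optimizing over $\delta$ gives, uniformly in $P$,
$$B(P)-B_\gamma(P)\le\mathbb E_P\big[L(\theta,\delta^*(Y))\mathbf 1\{i_P>\gamma\}\big]+o(1).\tag{7}$$

Fix $\eta\in(0,V)$ and let
$$\mathcal K=\{\nu:|\nu(g^*)-b(\nu^*)|\ge\eta\ \text{ or }\ |\nu(v)-V|\ge\eta\}.$$
This set is compact and excludes $\nu^*$, so $I<\mathsf C$ on it. By Lemma 6, the event $\{\nu_\theta\in\mathcal K\}$ contributes $o(1)$ to (7).

If $\nu_\theta\notin\mathcal K$, then $L(\theta,\delta^*(Y))\le b(\nu^*)+2\eta$ with probability $1-o(1)$. By Markov's inequality, outside an event of $\mathbb P_P$-probability at most $1/d$,
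$$i_P(\theta;Y)\le\sum_j\log\frac{p_{\theta_j}(Y_j)}{q(Y_j)}+\log d.$$
Given $\theta$, the sum has mean at most $\mathsf Cd$ and variance $d\,\nu_\theta(v)$. By the Berry–Esseen theorem, (7) is at most
$$(b(\nu^*)+2\eta)\max_{|V'-V|\le\eta}Q(z/\sqrt{V'})+o(1).$$
Letting $\eta\downarrow0$ completes the proof. ∎

## 5 Two estimators for the Poisson model

Throughout this section $L(\theta,a)=\|\theta-a\|^2/d$, and $\mathbf 1$ denotes the all-ones vector.

### 5.1 First-order optimality and the NPMLE

**Proposition 8.** *Let $\theta^{(i)}=h\mathbf 1$ for all $i$, so that $B(G_n)=0$. Let $\hat G$ be an NPMLE over either $[0,h]^d$ or $\mathbb R_+^d$, computed from all $n$ observations. Then, for every $i$,*
$$\mathbb E\,L\big(\theta^{(i)},\delta_{\hat G}(Y^{(i)})\big)\ge h\Big(he^{-h}-\frac{\log n}d\Big)_+^2.$$

For $t\in[0,h]$ we have $\mathrm{KL}(p_t\|p_{h/e})=t\log(t/h)+h/e\le h/e$, so $\mathsf C\le h/e$. Thus, for $h<1$ and $h/e<R<he^{-h}$, the minimax compound regret tends to zero while that of the NPMLE does not. The proposition makes no claim about the leave-one-out version of the NPMLE.

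*Proof.* First-order optimality gives $\frac1n\sum_if_\theta(Y^{(i)})/f_{\hat G}(Y^{(i)})\le1$ for all $\theta\in[0,h]^d$. Fix $i$, write $Y=Y^{(i)}$, and let $Z$ be the number of zero coordinates of $Y$. Choosing $\theta_j=h\mathbf 1\{Y_j>0\}$ yields
$$f_{\hat G}(Y)\ge e^{hZ}f_{h\mathbf 1}(Y)/n.$$

By concavity, $\log\frac{f_\theta(Y)}{f_{h\mathbf 1}(Y)}\le\langle Y/h-\mathbf 1,\theta-h\mathbf 1\rangle$. Average this over the posterior of $\hat G$. The posterior mean of $\log f_\theta(Y)$ is at least $\log f_{\hat G}(Y)$, because the difference is a KL divergence. Therefore
$$hZ-\log n\le\langle Y/h-\mathbf 1,\ \delta_{\hat G}(Y)-h\mathbf 1\rangle.$$
Take expectations and apply the Cauchy–Schwarz inequality, using $\mathbb EZ=de^{-h}$ and $\mathbb E\|Y/h-\mathbf 1\|^2=d/h$. ∎

### 5.2 A recursion that adapts to the prior

**Algorithm 1.** The inputs are the data, $h$, and an accuracy $\varepsilon\in(0,\frac12]$.

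1. Put $m=\lceil hd/\varepsilon\rceil+1$, $N=m^d$ and $\eta=\frac{\log N}{n\varepsilon}$. Let $G_1$ be uniform on the grid $\{h/m,2h/m,\dots,h\}^d$.
2. For $k=1,\dots,n$, set $G_{k+1}(\theta)=G_k(\theta)\Big(1-\eta+\eta\frac{f_\theta(Y^{(k)})}{f_{G_k}(Y^{(k)})}\Big)$.
3. Output $\hat G=\frac1n\sum_{k=1}^nG_k$.

**Theorem 9.** *Suppose $n\ge\varepsilon^{-2}\log N$. For $G\in\mathcal P([0,h]^d)$, put*
$$\Delta(G)=3\,\mathbb P_G\Big[i_G(\theta;Y)>\log\frac{n\varepsilon^2}{\log N}\Big]+13\varepsilon.$$
*Then*
$$\mathbb E\,H^2(f_G,f_{\hat G})\le\Delta(G)\qquad\text{and}\qquad\mathbb E\,r_{\delta_{\hat G}}(G)-B(G)\le(4h^2+h)\sqrt{\Delta(G)}.$$

**Remark 3.**

(i) With $\varepsilon=1/d$ and $d$ large, the threshold in $\Delta(G)$ is at least $\log n-4\log d$. By Lemma 6, the regret vanishes uniformly in $G$ when $R>\mathsf C$. It vanishes earlier for any prior of lower information, without knowledge of that prior. The algorithm makes one pass over the data, but its grid has size $e^{O(d\log d)}$.

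(ii) The same $\hat G$ serves every continuous coordinatewise loss. For instance, it gives posterior medians under absolute error. Indeed, if Assumption 2 holds with $(\varepsilon',\kappa)$, a Bayes rule for $\hat G$ has regret at most $4\varepsilon'+4\kappa\,\mathrm{TV}(f_G,f_{\hat G})$. Section 4.1 shows that $\kappa$ does not depend on $d$.

*Proof of Theorem 9.* Note that $\eta\le\varepsilon$. Rounding $\theta$ upward to the grid gives a point $\bar\theta$ with $f_{\bar\theta}\ge e^{-\varepsilon}f_\theta$. Put $\eta'=\eta e^{-\varepsilon}$. From $G_{n+1}(\bar\theta)\le1$ and $1-\eta+\eta x\ge(1-\eta)(1+\eta x)$, we obtain
$$\frac1n\sum_k\log\Big(1+\eta'\frac{f_\theta(Y^{(k)})}{f_{G_k}(Y^{(k)})}\Big)\le\frac{\log N}n-\log(1-\eta)\le\eta(1+3\varepsilon).\tag{8}$$

Write $\lambda=f_\theta/f_G$ and $x_k=f_G/f_{G_k}$. When $\lambda\le\varepsilon/\eta$, concavity gives
$$\log(1+\eta'\lambda x_k)\ge\frac{\eta'\lambda}\varepsilon\log(1+\varepsilon x_k)\ge\eta'\lambda\Big(\min\{x_k,3\}-\frac92\varepsilon\Big).$$
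Otherwise the left side is nonnegative.

Integrate (8) over an independent $\theta\sim G$ and take expectations, recalling that $Y^{(k)}$ is independent of $G_k$. The factor $\lambda$ turns the product of the marginals into the joint law of $(\theta,Y)$. Since $e^\varepsilon(1+3\varepsilon)\le1+8\varepsilon$, we get
$$\frac1n\sum_k\mathbb E\sum_yf_G(y)\min\{x_k(y),3\}\le1+13\varepsilon+3\,\mathbb P_G[\lambda>\varepsilon/\eta]=1+\Delta(G).$$
For $x>0$ we have $2-2x^{-1/2}\le\min\{x,3\}-1$. Hence $H^2(f_G,f_{G_k})\le\sum_yf_G\min\{x_k,3\}-1$, and the first claim follows from the convexity of $H^2$.

For the second claim, put $D=|f_{\hat G}-f_G|$. Both posterior means lie in $[0,h]^d$, so (1) gives
$$\sum_yf_G(y)\big(\delta_{\hat G,j}(y)-\delta_{G,j}(y)\big)^2\le h\sum_y\big\{(y_j+1)D(y+e_j)+hD(y)\big\}=h\sum_y(y_j+h)D(y).$$
Under either mixture, $\mathbb E(Y_j+h)^2\le4h^2+h$. By the Cauchy–Schwarz inequality, the right side is at most $2h\sqrt{4h^2+h}\,H(f_G,f_{\hat G})\le(4h^2+h)H(f_G,f_{\hat G})$. Average over $j$ and apply Jensen's inequality. ∎

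## 6 Sharp rates in fixed dimension

When $d$ is fixed, the regret tends to zero and the question is its rate. The following result settles the conjecture in [JPW22, Section 6].

**Theorem 10.** *Fix $d\ge1$ and $h,s>0$. In the Poisson model with loss $\|\theta-a\|^2$, as $n\to\infty$, the minimax EB regret has the following orders.*

*(a) Over all priors on $[0,h]^d$, it is $\Theta\Big(\frac1n\big(\frac{\log n}{\log\log n}\big)^{d+1}\Big)$.*

*(b) Over all priors on $\mathbb R_+^d$ with $G(\theta_j\ge t)\le2e^{-t/s}$ for all $j$ and $t>0$, it is $\Theta\Big(\frac{(\log n)^{d+2}}n\Big)$.*

The upper bounds are those of [JPW22, Section 6], attained by the constrained minimum-distance estimator in (a) and the unconstrained one in (b); see also [JPTW23]. The case $d=1$ of the lower bounds is due to [PW21]. Appendix B proves the lower bounds for all $d$.

## Appendix A. Auxiliary results

**Proof of Lemma 5.** Every scalar risk function $g$ satisfies
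$$|g(t)-g(t')|\le\sup_a|\ell(t,a)-\ell(t',a)|+\mathrm{TV}(p_t,p_{t'}).$$
By the Arzelà–Ascoli theorem, these functions form a totally bounded subset of $C(\Theta)$. This gives $g_1,\dots,g_J$.

It remains to show that the functions $t\mapsto\mathbb E_t\varphi$, with $\varphi$ bounded, are dense in $C(\Theta)$. If they were not, the Hahn–Banach and Riesz theorems would give a nonzero signed measure $\sigma$ annihilating all of them. Then $\sigma(\Theta)=0$ and $\int p_t\,\sigma(dt)=0$ almost everywhere. The normalized positive and negative parts of $\sigma$ would be distinct priors with the same mixture, contradicting Assumption 3. ∎

**Proof of Lemma 6.** Let $q_0$ be the density proportional to $\sup_tp_t$. For $\nu$ with $I(\nu)<R$, choose $\alpha\in(0,1)$ with $I(\nu)-\log(1-\alpha)<R$, and put $q_\nu=(1-\alpha)p_\nu+\alpha q_0$.

The ratios $p_t/q_\nu$ are uniformly bounded, and $u\log u$ and $u\log^2u$ extend continuously to $u=0$. Hence $D_\nu(t)=\mathrm{KL}(p_t\|q_\nu)$ is continuous, and $\log(p_t/q_\nu)$ has uniformly bounded second moment under $p_t$. Also $\nu(D_\nu)<R$. Since $I(\nu')\le\nu'(D_\nu)$ for all $\nu'$, this shows in passing that $\{I<R\}$ is open.

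By compactness, there are $\nu_1,\dots,\nu_J$ and $s>0$ such that each $\nu\in\mathcal K$ satisfies $\nu(D_{\nu_k})<R-3s$ for some $k$. For $\nu_\theta\in\mathcal K$, take such a $k$ and write
$$i_P(\theta;Y)=\sum_j\log\frac{p_{\theta_j}(Y_j)}{q_{\nu_k}(Y_j)}+\log\frac{q_{\nu_k}^{\otimes d}(Y)}{f_P(Y)}.$$
By Chebyshev's inequality, the sum exceeds $d(R-2s)$ with probability $O(1/d)$, uniformly in $\theta$. By Markov's inequality, the last term exceeds $ds$ for some $k$ with probability at most $Je^{-ds}$. ∎

**Proof of Lemma 7.** Put $\alpha=d^{-2/3}$. Binomial thinning splits $Y$ as $Y'+Z$, where $Y'$ and $Z$ are independent Poisson vectors with means $(1-\alpha)\theta$ and $\alpha\theta$. Among the two actions $a^k=\delta^k(Y')$, output the one that minimizes $\|a^k\|^2-2\langle a^k,Z\rangle/\alpha$.

Given $Y'$, this criterion is unbiased for $\|a^k-\theta\|^2-\|\theta\|^2$, with variance at most $4h^3d/\alpha$. So the risk is at most
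$$\mathbb E_\theta\min_kL(\theta,\delta^k(Y'))+\frac{4h^{3/2}}{\sqrt{\alpha d}}.$$
The squared Hellinger distance between the laws of $Y$ and $Y'$ is at most $\sum_j\theta_j(1-\sqrt{1-\alpha})^2\le hd\alpha^2$. Since $\mathrm{TV}\le H$ and $L\le h^2$, replacing $Y'$ by $Y$ costs at most $h^2\alpha\sqrt{hd}$. ∎

## Appendix B. Proof of Theorem 10

In case (a), let $\nu$ be uniform on $[0,h]$ and put $\beta=1$. In case (b), let $\nu$ be exponential with mean $s$ and put $\beta=2$. Write $p=p_\nu$, let $m(x)=(x+1)p(x+1)/p(x)$ be the scalar Bayes rule, and let $Kr(x)=\mathbb E_\nu[r(t)\mid X=x]$. The norm $\|\cdot\|$ is that of $L^2(p)$, or of $L^2(p^{\otimes d})$ for functions of $d$ variables. Constants depend only on $d,h,s$.

**Step 1: a space of visible perturbations.** Let $W_k$ be the space of functions $r(t)=\sum_{a<k}c_ae^{-at/k}$. Put $|r|_1=\sum_a|c_a|$, which bounds $\sup_{t\ge0}|r(t)|$. We claim that
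$$|r|_1\le A_k\|Kr\|,\qquad A_k=e^{O(k\log(k+1))}\text{ in (a)},\qquad A_k=e^{O(k)}\text{ in (b)}.\tag{9}$$

View $r$ as a polynomial in $\xi=e^{-t/k}$. In case (a), $\xi$ has density at least $k/h$ on $J=[e^{-h/k},1]$, and $|J|\asymp1/k$. In case (b), it has density at least $(k/s)2^{-k/s}$ on $J=[\frac12,1]$.

By the three-term recurrence, the coefficients of the Legendre polynomial of degree $a$ have absolute sum at most $3^a$. After the affine change of variable to $J$, this sum is at most $(12/|J|)^a$. Expanding $r$ in these polynomials gives
$$|r|_1^2\le k^2(12/|J|)^{2k}\frac1{|J|}\int_Jr^2\,d\xi\le A_k\,\nu(r^2).$$

On the other hand, $\mathbb E_t(1-a/k)^X=e^{-at/k}$. Therefore
$$\nu(r^2)=\sum_ac_a\,\mathbb E\big[Kr(X)(1-a/k)^X\big]\le|r|_1\|Kr\|.$$
Together these prove (9). In particular, $KW_k$ has dimension $k$, and it contains the constants.

**Step 2: the regret form.** On $KW_k$, consider the quadratic form
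$$\mathcal E(u)=\sum_{x\ge0}p(x)m(x)^2(u(x+1)-u(x))^2=\sum_{x\ge1}x\,m(x-1)\,p(x)(u(x)-u(x-1))^2.$$
Choose an orthonormal basis $u_0=1,u_1,\dots,u_{k-1}$ that diagonalizes $\mathcal E$, with eigenvalues $0=\lambda_0\le\lambda_1\le\cdots$.

In case (a), monotonicity of the Bayes rule gives $0<m(0)\le m(x)\le h$. In case (b), $m(x)=(x+1)s/(1+s)$. In both cases $x\,m(x-1)\ge cx^\beta$, and there are $\omega<1$ and $x_0\ge1$ such that $p(x+1)\le\omega p(x)$ for $x\ge x_0$.

Let $x_0\le a<k$. The span of $u_0,\dots,u_a$ contains a unit vector $u$ that vanishes on $\{0,\dots,a-1\}$. With the convention $u(-1)=0$, we have $\|u(\cdot-1)\|^2\le\omega$. Hence
$$\lambda_a\ge\mathcal E(u)\ge ca^\beta\|u-u(\cdot-1)\|^2\ge c(1-\sqrt\omega)^2a^\beta.\tag{10}$$

**Step 3: a cube of priors.** Take the largest $k$ with $(kA_k)^d\le n^{1/6}$. Then $k\gtrsim\log n/\log\log n$ in (a), and $k\gtrsim\log n$ in (b).

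Write $u_a=Kr_a$. By (9), both $r_a$ and $u_a$ are bounded by $A_k$. For nonzero $\alpha\in\{0,\dots,k-1\}^d$, let $r_\alpha$ and $u_\alpha$ be the corresponding tensor products. For signs $\sigma=(\sigma_\alpha)$ and $\tau=1/(4\sqrt n)$, define
$$dG_\sigma=\Big(1+\tau\sum_\alpha\sigma_\alpha r_\alpha\Big)d\nu^{\otimes d},\qquad U_\sigma=\tau\sum_\alpha\sigma_\alpha u_\alpha.$$
The perturbation of the density has mean zero, and both it and $U_\sigma$ are bounded by $n^{-1/3}/4$. So $G_\sigma$ is a prior in the required class, and $f_{G_\sigma}=(1+U_\sigma)p^{\otimes d}$.

Define $(Du)_j(y)=m(y_j)(u(y+e_j)-u(y))$ and $\delta^0(y)=(m(y_j))_{j\le d}$. By (1),
$$\delta_{G_\sigma}=\delta^0+\frac{DU_\sigma}{1+U_\sigma},\qquad\text{so}\qquad\|\delta_{G_\sigma}-\delta^0-DU_\sigma\|^2=O(n^{-4/3}).$$
The functions $Du_\alpha$ are orthogonal, with squared norms $\lambda_\alpha=\sum_j\lambda_{\alpha_j}$.

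Given an estimator $\hat\delta$ of finite risk, let $\hat s_\alpha$ be the coefficient of $Du_\alpha$ in the orthogonal projection of $\hat\delta-\delta^0$, omitting indices with $\lambda_\alpha=0$. Since $f_{G_\sigma}\ge p^{\otimes d}/2$, Bessel's inequality shows that the regret at $G_\sigma$ is at least
$$\frac12\mathbb E\|\hat\delta-\delta_{G_\sigma}\|^2\ge\frac14\sum_\alpha\lambda_\alpha\,\mathbb E(\hat s_\alpha-\tau\sigma_\alpha)^2-O(n^{-4/3}).$$

If $\sigma$ and $\sigma'$ differ in one sign, then $\chi^2(f_{G_\sigma}\|f_{G_{\sigma'}})\le8\tau^2=1/(2n)$. By Pinsker's inequality, the two laws of the sample are within $1/2$ in total variation. Assouad's two-point argument then shows that the average over $\sigma$ of each $\mathbb E(\hat s_\alpha-\tau\sigma_\alpha)^2$ is at least $\tau^2/4$.

Finally, (10) gives $\sum_\alpha\lambda_\alpha=dk^{d-1}\sum_a\lambda_a\gtrsim k^{d+\beta}$. The minimax regret is therefore $\Omega(k^{d+\beta}/n)$, which proves both lower bounds. ∎
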